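\documentclass[10pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}

\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{prop}[definition]{Proposition}
\newtheorem{cor}[definition]{Corollary}
\newtheorem{lem}[definition]{Lemma}

\numberwithin{equation}{section}

\newcommand{\mb}{\mathbb}
\newcommand{\mc}{\mathcal}
\newcommand{\bs}{\boldsymbol}
\newcommand{\lcm}{\operatorname{lcm}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title{On Gallagher's theorem without monotonicity or convexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary 11J83; Secondary 11K60, 11J13}

\begin{abstract}
In 1962 Gallagher extended Khintchine's theorem to sequences of solid targets in $\mb{R}^{k}$ with decreasing volumes. We treat arbitrary sequences of solid targets, and give an explicit series whose divergence is necessary and sufficient for almost every point to be approximable. In dimension one it is Catlin's series. In higher dimension it cannot be replaced by the sum of the volumes, even when the targets are boxes. The criterion comes from a more general theorem, which determines up to a constant the measure of the set of points lying in a prescribed solid neighbourhood of some rational point; the coordinates may have different denominators. As applications we prove a Duffin--Schaeffer theorem for all solid targets, we give a simple condition under which the sum of the volumes is the right series, and we extend the criterion to systems of linear forms.
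\end{abstract}

\maketitle

\section{Introduction}

\subsection{Notation}

We put $\mb{N}=\{1,2,\dotsc\}$ and $[k]=\{1,\dotsc,k\}$. The letter $p$ always stands for a prime, $\varphi$ is Euler's function, and $\lambda$ is Lebesgue measure in any dimension. The symbols $\ll$, $\gg$, $\asymp$ have their usual meaning. Implied constants may depend on the dimension $k$, and on nothing else unless we say so. We set $\sup\emptyset=0$ and $\log^{+}x=\max\{0,\log x\}$. For $x\in\mb{R}$ let $\|x\|$ be the distance from $x$ to $\mb{Z}$, and for $\bs{x}\in\mb{R}^{k}$ let $\langle\bs{x}\rangle:=(\|x_{1}\|,\dotsc,\|x_{k}\|)$. For $r\in\mb{N}$ and $\alpha\in\mb{R}$ we write
$$\delta_{r}(\alpha):=\min\left\{\left|\alpha-a/r\right|:a\in\mb{Z},\ \gcd(a,r)=1\right\}.$$

\subsection{Main result}

A subset of $[0,\infty)^{k}$ is called \emph{solid} if it is a union, possibly empty, of boxes $[0,t_{1})\times\dotsb\times[0,t_{k})$. Up to their boundaries, which are null, these are the sets that are closed under decreasing any coordinate. Let $\mc{U}=(U_{q})_{q\in\mb{N}}$ be a sequence of solid subsets of $[0,1/2)^{k}$, and let
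$$W(\mc{U}):=\left\{\bs{\alpha}\in[0,1)^{k}:\langle q\bs{\alpha}\rangle\in U_{q}\text{ for infinitely many }q\in\mb{N}\right\}.$$
Cubes give simultaneous approximation, boxes give weighted approximation, and the regions $x_{1}\dotsm x_{k}<\psi(q)$ give multiplicative approximation. Gallagher \cite{G62} proved that if $\lambda(U_{q})$ is non-increasing, then $W(\mc{U})$ is null or full according as $\sum_{q}\lambda(U_{q})$ converges or diverges. In this paper we determine $\lambda(W(\mc{U}))$ for every sequence $\mc{U}$.

For $k=1$ and $U_{q}=[0,\psi(q))$, Duffin and Schaeffer \cite{DS} showed that $\sum_{q}\psi(q)$ is the wrong series when $\psi$ is not monotonic. Catlin \cite{Cat} conjectured that the right one is
\begin{equation}
\label{eq:catlin}
\sum_{r=1}^{\infty}\varphi(r)\sup_{q:\,r\mid q}\frac{\psi(q)}{q},
\end{equation}
and this was proved by Koukoulopoulos and Maynard \cite{KM}. For $k\geq2$, monotonicity has been removed for particular shapes. Gallagher \cite{G65} did so for cubes, and Pollington and Vaughan \cite{PV} did so for cubes with coprime numerators; see \cite[Chapter 3]{Har} for other convex domains. Beresnevich, Haynes and Velani \cite[\S1.1]{BHV} pointed out that all the available methods needed either monotonicity or convexity, and that monotonicity appeared to be unremovable from Gallagher's argument for general targets. They made two conjectures for the multiplicative regions. The one with coprime numerators was corrected and proved by Fr\"uhwirth and Hauke \cite{FH}. The one with unrestricted numerators was taken up by Hauke-Treuer and Ram\'irez \cite{HR} and is now also a theorem; Tan and Zhou \cite{TZ} prove it with an arbitrary inhomogeneous shift. As far as we know, no criterion was available for general solid targets, or even for boxes with arbitrary side lengths.

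Following Catlin, we first collect the targets that are centred at the same rational point. For $\bs{r}\in\mb{N}^{k}$ let
\begin{equation}
\label{eq:V}
V_{\bs{r}}:=\bigcup_{q:\ r_{1},\dotsc,r_{k}\mid q}q^{-1}U_{q}.
\end{equation}
The obvious analogue of (\ref{eq:catlin}) is $\sum_{\bs{r}}\varphi(r_{1})\dotsm\varphi(r_{k})\lambda(V_{\bs{r}})$. For $k\geq2$ this series can diverge, together with $\sum_{q}\lambda(U_{q})$, while $W(\mc{U})$ is null; see Example \ref{ex:boxes}. The reason is that many distinct rational points may share a coordinate.

The necessary correction is easiest to see in the plane. For $k=2$ put
\begin{align*}
d_{1}(r,x)&:=\sum_{s=1}^{\infty}\varphi(s)\,\lambda\{y:(x,y)\in V_{(r,s)}\},&\theta_{1}(r)&:=\sup\{x>0:d_{1}(r,x)>1\},\\
d_{2}(s,y)&:=\sum_{r=1}^{\infty}\varphi(r)\,\lambda\{x:(x,y)\in V_{(r,s)}\},&\theta_{2}(s)&:=\sup\{y>0:d_{2}(s,y)>1\}.
\end{align*}

\begin{prop}
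\label{prop:plane}
Let $k=2$. The set $W(\mc{U})$ is null if the three series
\begin{gather*}
\sum_{r}\varphi(r)\theta_{1}(r),\qquad\sum_{s}\varphi(s)\theta_{2}(s),\\
\sum_{r,s}\varphi(r)\varphi(s)\,\lambda\left\{(x,y)\in V_{(r,s)}:x>\theta_{1}(r),\ y>\theta_{2}(s)\right\}
\end{gather*}
all converge, and it is full otherwise.
\end{prop}

For the weighted problem $\|q\alpha_{1}\|<\psi_{1}(q)$, $\|q\alpha_{2}\|<\psi_{2}(q)$, for instance, we have
$$d_{1}(r,x)=\sum_{s=1}^{\infty}\varphi(s)\sup\left\{\frac{\psi_{2}(q)}{q}:r\mid q,\ s\mid q,\ \frac{\psi_{1}(q)}{q}>x\right\}.$$
The meaning of $\theta_{1}$ is as follows. If $\alpha_{1}$ is within $\theta_{1}(r)$ of a reduced fraction with denominator $r$, then a positive proportion of all $\alpha_{2}$ complete it to a solution. This part of the problem is thus one-dimensional and should be counted only once. The third series counts what remains.

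In general the same correction is made recursively. Let $\Omega:=\mb{N}\times(0,1)$, with the measure $\mu$ given by $d\mu(r,x)=\varphi(r)\,dx$. We call $r$ the denominator of $(r,x)$. For a finite set $K$, we write $\mu^{K}$ for the product measure on $\Omega^{K}$, and $z_{I}$ for the projection of $z\in\Omega^{K}$ to $\Omega^{I}$, where $I\subseteq K$. The section of $H\subseteq\Omega^{K}$ above $y\in\Omega^{I}$ is $H_{y}:=\{z\in\Omega^{K\setminus I}:(y,z)\in H\}$.

\begin{definition}
\label{def:S}
Let $K\neq\emptyset$ and let $H\subseteq\Omega^{K}$ be a Borel set. We define the \emph{Catlin sum} $S(H)\in[0,\infty]$ by induction on $\#K$.
\begin{itemize}
\item[$i)$] A point of $\Omega^{K}$ is \emph{heavy} if it lies in $H$. For $\emptyset\neq I\subsetneq K$, a point $y\in\Omega^{I}$ is \emph{heavy} if $S(H_{y})>1$.
\item[$ii)$] For $\emptyset\neq I\subseteq K$, let $M_{I}(H)$ be the set of heavy points $y\in\Omega^{I}$ such that no projection $y_{J}$ with $\emptyset\neq J\subsetneq I$ is heavy.
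\item[$iii)$] We set $S(H):=\sum_{\emptyset\neq I\subseteq K}\mu^{I}(M_{I}(H))$.
\end{itemize}
\end{definition}

If $\#K=1$, then $S(H)=\mu(H)$. Induction and Tonelli's theorem show that when $H$ depends on a parameter in a Borel way, so do $M_{I}(H)$ and $S(H)$. In particular, the definition makes sense.

We state the main theorem for families that need not arise from (\ref{eq:V}). Given any family $\mc{V}=(V_{\bs{r}})_{\bs{r}\in\mb{N}^{k}}$ of solid subsets of $[0,1)^{k}$, let
\begin{align*}
E_{\bs{r}}&:=\left\{\bs{\alpha}\in[0,1)^{k}:(\delta_{r_{1}}(\alpha_{1}),\dotsc,\delta_{r_{k}}(\alpha_{k}))\in V_{\bs{r}}\right\},\\
H(\mc{V})&:=\left\{((r_{1},x_{1}),\dotsc,(r_{k},x_{k}))\in\Omega^{k}:\bs{x}\in V_{\bs{r}}\right\}.
\end{align*}
We say that $\mc{V}$ is \emph{shrinking} if $\diam V_{\bs{r}}\to0$ as $\max_{i}r_{i}\to\infty$.

\begin{theorem}
\label{thm:main}
Let $k\geq1$, let $\mc{V}$ be any family of solid subsets of $[0,1)^{k}$, and let $S:=S(H(\mc{V}))$.
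\begin{itemize}
\item[$i)$] We have $\lambda\left(\bigcup_{\bs{r}}E_{\bs{r}}\right)\asymp\min\{1,S\}$, with constants depending only on $k$.
\item[$ii)$] If $\mc{V}$ is shrinking, then the set of points that lie in infinitely many $E_{\bs{r}}$ is null if $S<\infty$ and full if $S=\infty$.
\end{itemize}
\end{theorem}

For a sequence $\mc{U}$ as above we put $S(\mc{U}):=S(H(\mc{V}))$, where $\mc{V}$ is given by (\ref{eq:V}). For $k=1$ this is the series (\ref{eq:catlin}). The general form of Gallagher's theorem is the following.

\begin{cor}
\label{cor:gallagher}
Let $k\geq1$ and let $\mc{U}$ be any sequence of solid subsets of $[0,1/2)^{k}$. Then
$$\lambda(W(\mc{U}))=\begin{cases}0&\text{if }S(\mc{U})<\infty,\\1&\text{if }S(\mc{U})=\infty.\end{cases}$$
Moreover, the set of $\bs{\alpha}\in[0,1)^{k}$ with $\langle q\bs{\alpha}\rangle\in U_{q}$ for at least one $q$ has measure $\asymp\min\{1,S(\mc{U})\}$.
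\end{cor}

The upper bounds in Theorem \ref{thm:main} follow from a first moment. For the lower bounds, the usual second moment of the number of solutions can be far too large. Instead, we resolve the targets into products of thin shells and give each product a weight, in such a way that no partial approximation carries too much weight in total. With such weights, the second moment in $k$ variables reduces to a bilinear estimate in one variable. We deduce that estimate from the bilinear version of the Koukoulopoulos--Maynard bound due to Hauke-Treuer, Vazquez and Walker \cite{HVW}, which is the one deep result that we use.

Recursive truncations like Definition \ref{def:S} are known in probability, in the work of Kallenberg and Szulga on multiple Poisson integrals \cite{KS} and of Lata\l a and Zinn on $U$-statistics \cite{LZ}. Our weights are analogues of Talagrand's spread measures \cite{Tal}. The use of correlations of functions, rather than overlaps of sets, to handle non-convex targets appears in \cite{FH}.

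\subsection{Applications I}

In two situations the Catlin sum can be replaced by a simpler series. The first is approximation with coprime numerators.

\begin{cor}
\label{cor:DS}
Let $k\geq1$ and let $\mc{U}$ be any sequence of solid subsets of $[0,1/2)^{k}$. Consider the set of $\bs{\alpha}\in[0,1)^{k}$ for which there are infinitely many $(\bs{a},q)\in\mb{Z}^{k}\times\mb{N}$ with
$$(|q\alpha_{1}-a_{1}|,\dotsc,|q\alpha_{k}-a_{k}|)\in U_{q}\quad\text{and}\quad\gcd(a_{i},q)=1\quad(i\in[k]).$$
This set is null or full according as $\sum_{q}(\varphi(q)/q)^{k}\lambda(U_{q})$ converges or diverges.
\end{cor}

For cubes this is due to \cite{PV} when $k\geq2$ and to \cite{KM} when $k=1$. For boxes it is a weighted Duffin--Schaeffer theorem. The multiplicative set in \cite{FH} is slightly different, as its targets extend beyond $[0,1/2)^{k}$, but it too is of the form considered in Theorem \ref{thm:main}.

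The second situation is that of targets without very long arms.

\begin{cor}
\label{cor:volume}
Let $k\geq2$ and let $\mc{U}$ be a sequence of solid subsets of $[0,1/2)^{k}$. Suppose that there are $C,\eta>0$ such that $U_{q}\subseteq[0,C\lambda(U_{q})^{\eta}]^{k}$ for all $q$. Then $W(\mc{U})$ is null or full according as $\sum_{q}\lambda(U_{q})$ converges or diverges.
\end{cor}

Cubes satisfy the hypothesis, so this contains the theorem of \cite{G65}. It also gives another proof of the homogeneous multiplicative theorem mentioned above. Indeed, for $0<\psi\leq1/2$, the part of $\{x_{1}\dotsm x_{k}<\psi\}$ in the cube $[0,\frac{1}{2}\psi^{1/(2k)})^{k}$ has volume $\asymp\psi(\log1/\psi)^{k-1}$, and it satisfies the hypothesis with $\eta=1/(2k)$. Example \ref{ex:boxes} shows that the hypothesis cannot be weakened to $\diam U_{q}\to0$.

\subsection{Applications II}

The quantitative part of Corollary \ref{cor:gallagher} allows us to pass to systems of linear forms. Let $n\geq1$, and for each $\bs{q}\in\mb{Z}^{n}\setminus\{\bs{0}\}$ let $U_{\bs{q}}\subseteq[0,1/2)^{k}$ be solid. Let $\mc{P}$ contain exactly one vector from each pair $\pm\bs{u}$ of primitive vectors of $\mb{Z}^{n}$. For $\bs{u}\in\mc{P}$ put $\mc{U}^{\bs{u}}:=(U_{q\bs{u}}\cup U_{-q\bs{u}})_{q\in\mb{N}}$.

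\begin{cor}
\label{cor:forms}
The set of matrices $\bs{X}\in[0,1)^{n\times k}$ such that $\langle\bs{q}\bs{X}\rangle\in U_{\bs{q}}$ for infinitely many row vectors $\bs{q}\in\mb{Z}^{n}\setminus\{\bs{0}\}$ is null or full according as $\sum_{\bs{u}\in\mc{P}}S(\mc{U}^{\bs{u}})$ is finite or infinite.
\end{cor}

For cubes, the Duffin--Schaeffer problem for linear forms was solved by Ram\'irez \cite{Ram}. Corollary \ref{cor:forms} covers weighted and multiplicative targets as well, with an arbitrary dependence on $\bs{q}$.

\section{Proof of Theorem \ref{thm:main}}

We begin with the weights. For a Borel function $w:\Omega^{K}\to[0,\infty)$ and $I\subseteq K$, the marginal of $w$ on $I$ is
$$w_{I}(y):=\int_{\Omega^{K\setminus I}}w(y,z)\,d\mu^{K\setminus I}(z)\qquad(y\in\Omega^{I}).$$
Thus $w_{K}=w$, while $w_{\emptyset}$ is the total integral of $w$, which we denote by $\|w\|_{1}$.

\begin{definition}
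The function $w$ is \emph{spread} if $w_{I}(y)\leq1$ for all $I\subseteq K$ and all $y\in\Omega^{I}$, including the cases $I=\emptyset$ and $I=K$.
\end{definition}

The lower bounds rest on two propositions. The first is combinatorial and is proved in Section \ref{sec:spread}.

\begin{prop}
\label{prop:spread}
There is a constant $c_{k}>0$ such that the following holds for every Borel set $H\subseteq\Omega^{k}$.
\begin{itemize}
\item[$i)$] There is a spread function $w$ that vanishes outside $H$ and has $\|w\|_{1}\geq c_{k}\min\{1,S(H)\}$.
\item[$ii)$] If $S(H)=\infty$ and $N\in\mb{N}$, then $w$ can be chosen so that it also vanishes at all points whose denominators are all at most $N$.
\end{itemize}
\end{prop}

The second contains the arithmetic and is proved in Section \ref{sec:moment}.

\begin{prop}
\label{prop:moment}
Let $\mc{V}$ be any family of solid subsets of $[0,1)^{k}$, and let $w$ be a spread function that vanishes outside $H(\mc{V})$. Then $\lambda\left(\bigcup_{\bs{r}}E_{\bs{r}}\right)\gg\|w\|_{1}$.
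\end{prop}

Now fix $\mc{V}$. We write $H:=H(\mc{V})$ and $S:=S(H)$, and we let $W$ be the set of points that lie in infinitely many $E_{\bs{r}}$.

\begin{lem}
\label{lem:upper}
We have $\lambda\left(\bigcup_{\bs{r}}E_{\bs{r}}\right)\leq2^{k}S$. If $\mc{V}$ is shrinking and $S<\infty$, then $\lambda(W)=0$.
\end{lem}

\begin{proof}
We may restrict to points $\bs{\alpha}$ with irrational coordinates. Let $Z(\bs{\alpha})$ be the number of pairs $(I,(r_{i})_{i\in I})$, with $\emptyset\neq I\subseteq[k]$, such that
\begin{equation}
\label{eq:hit}
\left((r_{i},\delta_{r_{i}}(\alpha_{i}))\right)_{i\in I}\in M_{I}(H).
\end{equation}
For every Borel set $B\subseteq(0,1)$ we have $\lambda\{\alpha\in[0,1):\delta_{r}(\alpha)\in B\}\leq2\varphi(r)\lambda(B)$. Hence
$$\int_{[0,1)^{k}}Z(\bs{\alpha})\,d\bs{\alpha}\leq\sum_{I}2^{\#I}\mu^{I}(M_{I}(H))\leq2^{k}S.$$
If $\bs{\alpha}\in E_{\bs{r}}$, then the point $((r_{i},\delta_{r_{i}}(\alpha_{i})))_{i\in[k]}$ lies in $H$, so it is heavy. Choosing a heavy projection of it with $\#I$ as small as possible, we obtain (\ref{eq:hit}). Thus $Z\geq1$ on $\bigcup E_{\bs{r}}$, which gives the first claim.

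If $S<\infty$, then $Z$ is finite almost everywhere. Suppose that $Z(\bs{\alpha})<\infty$ and $\bs{\alpha}\in W$. Then the same pair $(I,(r_{i})_{i\in I})$ arises from infinitely many $\bs{r}$. For any $i\in I$, all the corresponding sets $V_{\bs{r}}$ have diameter at least the fixed positive number $\delta_{r_{i}}(\alpha_{i})$. This is impossible if $\mc{V}$ is shrinking.
\end{proof}

We also need a zero--one law. Gallagher \cite{G61} proved that, for any function $\Delta:\mb{N}\to[0,\infty)$, the set of $\alpha\in[0,1)$ with $\delta_{r}(\alpha)<\Delta(r)$ for infinitely many $r$ is null or full. We lift this to $k$ variables by the cross fibering argument of \cite{BHV}.

\begin{lem}
\label{lem:zeroone}
If $\mc{V}$ is shrinking, then $\lambda(W)\in\{0,1\}$.
\end{lem}

\begin{proof}
Fix $\alpha_{2},\dotsc,\alpha_{k}$. For $r\in\mb{N}$, let $\Delta(r)$ be the supremum of all $x\geq0$ such that
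$$(x,\delta_{r_{2}}(\alpha_{2}),\dotsc,\delta_{r_{k}}(\alpha_{k}))\in V_{(r,r_{2},\dotsc,r_{k})}\quad\text{for some }r_{2},\dotsc,r_{k}.$$
Since the sets $V_{\bs{r}}$ are solid, $\bs{\alpha}$ lies in some $E_{\bs{r}}$ with $r_{1}=r$ if and only if $\delta_{r}(\alpha_{1})<\Delta(r)$. If $\alpha_{1}$ is irrational, there are only finitely many such $\bs{r}$ for each $r$, because $\mc{V}$ is shrinking. So, for irrational $\alpha_{1}$, we have $\bs{\alpha}\in W$ if and only if $\delta_{r}(\alpha_{1})<\Delta(r)$ for infinitely many $r$.

By Gallagher's law, each fibre of $W$ in the first direction is null or full. Therefore the indicator function of $W$ agrees almost everywhere with its average over $\alpha_{1}$. The same holds for each of the other variables. Averaging over all of them in turn, we see that this function is almost everywhere constant.
\end{proof}

Part $i)$ of Theorem \ref{thm:main} follows from Lemma \ref{lem:upper} and Propositions \ref{prop:spread} and \ref{prop:moment}. The convergence case of part $ii)$ is contained in Lemma \ref{lem:upper}.

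Finally, suppose that $\mc{V}$ is shrinking and $S=\infty$. Given $N$, take $w$ as in part $ii)$ of Proposition \ref{prop:spread}. We apply Proposition \ref{prop:moment} to the family obtained from $\mc{V}$ by making $V_{\bs{r}}$ empty whenever $\max_{i}r_{i}\leq N$. This gives
$$\lambda\Big(\bigcup_{\max_{i}r_{i}>N}E_{\bs{r}}\Big)\gg1,$$
uniformly in $N$. These unions decrease to $W$, so $\lambda(W)>0$. By Lemma \ref{lem:zeroone} we have $\lambda(W)=1$, and the theorem is proved.

\section{Proof of Proposition \ref{prop:spread}}
\label{sec:spread}

The point of Definition \ref{def:S} is that the sets $M_{I}(H)$ have small sections.

\begin{lem}
\label{lem:sections}
Let $H\subseteq\Omega^{K}$ be a Borel set and let $\emptyset\neq J\subsetneq I\subseteq K$. For all $y\in\Omega^{J}$ we have
$$\mu^{I\setminus J}\left(M_{I}(H)_{y}\right)\leq1.$$
\end{lem}

\begin{proof}
If $y$ is heavy for $H$, then the section is empty. Otherwise $S(H_{y})\leq1$. Let $\emptyset\neq J'\subseteq K\setminus J$ and $u\in\Omega^{J'}$. It is immediate from the definition that $u$ is heavy for $H_{y}$ if and only if $(y,u)$ is heavy for $H$. Hence $(y,u)\in M_{I}(H)$ implies $u\in M_{I\setminus J}(H_{y})$, and so
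$$\mu^{I\setminus J}\left(M_{I}(H)_{y}\right)\leq\mu^{I\setminus J}\left(M_{I\setminus J}(H_{y})\right)\leq S(H_{y})\leq1.\qedhere$$
\end{proof}

Let $c_{0}:=1$ and $c_{k}:=2^{-k-1}c_{k-1}$. We prove part $i)$ by induction on $k$, with the additional assertion that $w$ is jointly Borel when $H$ depends on a parameter in a Borel way. Assume that this is known in all dimensions from $1$ to $k-1$.

Let $\emptyset\neq I\subseteq[k]$, and let $M\subseteq M_{I}(H)$ be a Borel set of finite measure. We claim that there is a spread function $w$ with
\begin{equation}
\label{eq:extend}
\{w\neq0\}\subseteq\{z\in H:z_{I}\in M\}\quad\text{and}\quad\|w\|_{1}\geq c_{k-1}\min\{1,\mu^{I}(M)\}.
\end{equation}
Put $v:=\bs{1}_{M}/\max\{1,\mu^{I}(M)\}$. By Lemma \ref{lem:sections}, $v$ is a spread function on $\Omega^{I}$, and its integral is $\min\{1,\mu^{I}(M)\}$. If $I=[k]$, we take $w:=v$. Otherwise, each $y\in M$ satisfies $S(H_{y})>1$. The induction hypothesis then gives a spread function $w^{y}$ on $\Omega^{[k]\setminus I}$ that vanishes outside $H_{y}$ and has $\|w^{y}\|_{1}\geq c_{k-1}$. We set $w^{y}:=0$ for $y\notin M$, and
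$$w(y,z):=v(y)\,w^{y}(z).$$
This function is Borel and satisfies (\ref{eq:extend}). To bound its marginal on $J\subseteq[k]$, we integrate first over the coordinates outside $I\cup J$, which gives $v(y)\,(w^{y})_{J\setminus I}\leq v(y)$. We then integrate over the coordinates in $I\setminus J$, which gives at most $v_{I\cap J}\leq1$. So $w$ is spread, and the claim is proved.

For part $i)$, fix an ordering of the non-empty subsets of $[k]$, and let $I$ be the first one such that $\mu^{I}(M_{I}(H))\geq2^{-k}\min\{1,S(H)\}$. For $R\in\mb{N}$, let $M^{R}$ be the set of points of $M_{I}(H)$ whose denominators are all at most $R$. It has finite measure. Take the least $R$ with $\mu^{I}(M^{R})\geq2^{-k-1}\min\{1,S(H)\}$, and apply (\ref{eq:extend}) to $M^{R}$. This gives the required $w$. Both choices were made by taking the first suitable member of a countable list, so the construction is Borel in any parameter. This completes the induction.

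For part $ii)$, choose $I$ with $\mu^{I}(M_{I}(H))=\infty$. If $R$ is large enough, then $M:=M^{R}\setminus M^{N}$ has measure at least $1$, and we apply (\ref{eq:extend}) to this set.

\section{Proof of Proposition \ref{prop:moment}}
\label{sec:moment}

\subsection{Correlations of two shells}

To each $\omega=(r,x)\in\Omega$ we attach the $1$-periodic function
$$\kappa_{\omega}(\alpha):=\frac{1}{\varphi(r)x}\,\#\left\{a\in\mb{Z}:\gcd(a,r)=1,\ \frac{x}{2}<\left|\alpha-\frac{a}{r}\right|<x\right\}.$$
Its integral over $[0,1)$ is $1$. For $r,r'\in\mb{N}$ and $y>0$ we put
$$b(r,r'):=\frac{rr'}{\gcd(r,r')^{2}},\qquad P(r,r';y):=\prod_{\substack{p\mid b(r,r')\\p>y}}\left(1+\frac{1}{p}\right).$$
For $\omega=(r,x)$ and $\omega'=(r',x')$ we then define
\begin{align*}
L(\omega,\omega')&:=P\left(r,r';\lcm(r,r')\max\{x,x'\}\right),\\
D(\omega,\omega')&:=\begin{cases}\left(\varphi(r)\max\{x,x'\}\right)^{-1}&\text{if }r=r'\text{ and }x/2<x'<2x,\\0&\text{otherwise.}\end{cases}
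\end{align*}
Both functions are symmetric, $L\geq1$, and
\begin{equation}
\label{eq:schur}
\int_{\Omega}D(\omega,\omega')\,d\mu(\omega')\leq\frac{1}{2}+\log2<2\qquad(\omega\in\Omega).
\end{equation}

The next lemma is essentially the overlap estimate of Pollington and Vaughan \cite{PV}. We give the proof because we allow $r=r'$ and large radii. We use the following standard consequence of \cite[Theorem 01]{HT}: if $f$ is multiplicative and $0\leq f(p^{\nu})\leq2$ at all prime powers, then
\begin{equation}
\label{eq:mean}
\sum_{c\leq y}f(c)\ll\frac{y}{\log2y}\exp\Big(\sum_{p\leq y}\frac{f(p)}{p}\Big)\qquad(y\geq1).
\end{equation}

\begin{lem}
\label{lem:overlap}
For all $\omega,\omega'\in\Omega$ we have $\int_{0}^{1}\kappa_{\omega}\kappa_{\omega'}\,d\alpha\ll D(\omega,\omega')+L(\omega,\omega')$.
\end{lem}

\begin{proof}
Write $\ell:=\lcm(r,r')$, $b:=b(r,r')$ and $\Delta:=\ell\max\{x,x'\}$. After unfolding, the quantity $\varphi(r)\varphi(r')xx'\int_{0}^{1}\kappa_{\omega}\kappa_{\omega'}$ becomes a sum over pairs of reduced fractions $a/r\in[0,1)$ and $a'/r'\in\mb{R}$. Each term is the measure of the intersection of the two shells around these fractions, and is at most $\min\{x,x'\}$. Write $a/r-a'/r'=c/\ell$ with $c\in\mb{Z}$. The term vanishes unless $|c|<2\Delta$.

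The value $c=0$ occurs only if $r=r'$, and then for $\varphi(r)$ pairs. These concentric shells are disjoint unless $x/2<x'<2x$. So these terms contribute at most $D(\omega,\omega')$ to the integral.

For $c\neq0$, the number $n(c)$ of pairs equals the number of ways of writing $c/\ell$ in $\mb{Q}/\mb{Z}$ as an element of order $r$ minus an element of order $r'$. This number is a product of local factors. Let $p\mid\ell$, and let $e\geq f$ be the exponents of $p$ in $r$ and $r'$, in some order. If $e>f$, the local factor is $\varphi(p^{f})$ when $p\nmid c$, and $0$ when $p\mid c$. If $e=f$, it is $p^{e-1}(p-2)$ when $p\nmid c$, and $\varphi(p^{e})$ when $p\mid c$. On division by $\varphi(p^{e})\varphi(p^{f})/p^{e}$, these four values become
$$\frac{p}{p-1},\qquad0,\qquad\frac{p(p-2)}{(p-1)^{2}}\leq1,\qquad\frac{p}{p-1}.$$
The primes with $e>f$ are those dividing $b$. Hence $n(c)=0$ unless $\gcd(c,b)=1$, and in all cases
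$$n(c)\leq\frac{\varphi(r)\varphi(r')}{\ell}\cdot\frac{b}{\varphi(b)}\cdot\frac{|c|}{\varphi(|c|)}.$$
By (\ref{eq:mean}) and Mertens' theorem,
$$\sum_{\substack{1\leq c\leq2\Delta\\\gcd(c,b)=1}}\frac{c}{\varphi(c)}\ll\Delta\prod_{\substack{p\mid b\\p\leq2\Delta}}\left(1-\frac{1}{p}\right);$$
this is trivially true when $2\Delta<1$. It follows that
$$\sum_{0<|c|<2\Delta}n(c)\ll\varphi(r)\varphi(r')\max\{x,x'\}\,P(r,r';\Delta).$$
Multiplying by $\min\{x,x'\}$ and dividing by $\varphi(r)\varphi(r')xx'$, we see that the terms with $c\neq0$ contribute $\ll L(\omega,\omega')$.
\end{proof}

\subsection{Averaging the arithmetic factor}

For $t\geq1$, let $\sigma(r,r';t)$ be the sum of $1/p$ over the primes $p\geq t$ that divide $b(r,r')$. The following result is \cite[Theorem 1.7]{HVW}, in the case $f=g=\varphi$, $C=1$, $\varepsilon=1/4$.

\begin{theorem}[Hauke-Treuer--Vazquez--Walker]
\label{thm:HVW}
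Let $\psi,\theta:\mb{N}\to[0,\infty)$ be finitely supported, and let $t\geq1$. Let $\mc{E}$ be the set of pairs $(r,r')$ such that
$$\max\{r'\psi(r),r\theta(r')\}\leq\gcd(r,r')\quad\text{and}\quad\sigma(r,r';t)\geq1.$$
Then, with an absolute implied constant,
$$\sum_{(r,r')\in\mc{E}}\frac{\varphi(r)\psi(r)}{r}\cdot\frac{\varphi(r')\theta(r')}{r'}\ll\Big(e^{-t}\sum_{r}\frac{\varphi(r)\psi(r)}{r}\sum_{r'}\frac{\varphi(r')\theta(r')}{r'}\Big)^{3/4}.$$
\end{theorem}

By monotone convergence, the assumption of finite support may be dropped.

\begin{lem}
\label{lem:bilinear}
Let $u,u':\Omega\to[0,1]$ be Borel functions with integrals $m,m'\leq1$. Then
$$\iint u(\omega)u'(\omega')L(\omega,\omega')^{k}\,d\mu(\omega)\,d\mu(\omega')\ll\sqrt{mm'}.$$
\end{lem}

\begin{proof}
Put $\rho(r):=\int_{0}^{1}u(r,x)\,dx$ and $\rho'(r'):=\int_{0}^{1}u'(r',x')\,dx'$. Thus $m=\sum\varphi(r)\rho(r)$ and $m'=\sum\varphi(r')\rho'(r')$. We may ignore those $r$ and $r'$ at which $\rho$ or $\rho'$ vanishes. Let
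$$\Delta_{0}(r,r'):=\lcm(r,r')\max\{\rho(r),\rho'(r')\},\qquad P_{0}(r,r'):=P(r,r';\Delta_{0}(r,r')).$$

We first remove the variables $x$ and $x'$. For $0<y\leq z$, Mertens' theorem gives
$$\prod_{y<p\leq z}\left(1+\frac{1}{p}\right)\ll\frac{\log(2+z)}{\log(2+y)}\ll1+\log\frac{z}{y}.$$
The ratio of $\Delta_{0}(r,r')$ to $\lcm(r,r')\max\{x,x'\}$ is at most $\max\{\rho(r)/x,\rho'(r')/x'\}$. Hence
$$L(\omega,\omega')\ll P_{0}(r,r')\left(1+\log^{+}\frac{\rho(r)}{x}\right)\left(1+\log^{+}\frac{\rho'(r')}{x'}\right).$$
Since $u\leq1$, we have
$$\int_{0}^{1}u(r,x)\left(1+\log^{+}\frac{\rho(r)}{x}\right)^{k}dx\leq\rho(r)+\int_{0}^{\rho(r)}\left(1+\log\frac{\rho(r)}{x}\right)^{k}dx\ll\rho(r),$$
and likewise for $u'$. It is therefore enough to show that
\begin{equation}
\label{eq:discrete}
\sum_{r,r'}\varphi(r)\rho(r)\,\varphi(r')\rho'(r')\,P_{0}(r,r')^{k}\ll\sqrt{mm'}.
\end{equation}

The pairs with $P_{0}\leq e$ contribute $\ll mm'$. Consider a pair with $P_{0}>e$. Then $\sigma(r,r';1)\geq1$, so there is a largest integer $t\geq1$ with $\sigma(r,r';t)\geq1$. As $\sigma(r,r';t+1)<1$, the primes greater than $t$ contribute a factor of at most $e$ to $P_{0}$. Consequently
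$$\Delta_{0}(r,r')\leq t\qquad\text{and}\qquad P_{0}(r,r')\leq e\prod_{j=1}^{t}\left(1+\frac{1}{j}\right)=e(t+1).$$
For each $t$ we apply Theorem \ref{thm:HVW} with $\psi(r)=r\rho(r)/t$ and $\theta(r')=r'\rho'(r')/t$. This gives
$$\sum_{\substack{\Delta_{0}(r,r')\leq t\\\sigma(r,r';t)\geq1}}\varphi(r)\rho(r)\,\varphi(r')\rho'(r')\ll t^{2}\left(\frac{e^{-t}mm'}{t^{2}}\right)^{3/4}.$$
So the left-hand side of (\ref{eq:discrete}) is
$$\ll mm'+(mm')^{3/4}\sum_{t=1}^{\infty}(t+1)^{k}t^{1/2}e^{-3t/4}\ll\sqrt{mm'},$$
because $mm'\leq1$.
\end{proof}

\subsection{From one variable to several}

Let $w$ be as in Proposition \ref{prop:moment}. We may assume that $\|w\|_{1}>0$. Define
$$F(\bs{\alpha}):=\int_{\Omega^{k}}w(\bs{\omega})\prod_{i=1}^{k}\kappa_{\omega_{i}}(\alpha_{i})\,d\mu^{k}(\bs{\omega})\qquad(\bs{\alpha}\in[0,1)^{k}).$$
Then $\int F=\|w\|_{1}$. If $F(\bs{\alpha})>0$, there is a point $((r_{i},x_{i}))_{i}\in H(\mc{V})$ with $\delta_{r_{i}}(\alpha_{i})<x_{i}$ for all $i$. Since $V_{\bs{r}}$ is solid, this implies $\bs{\alpha}\in E_{\bs{r}}$. By the Cauchy--Schwarz inequality, it now suffices to prove that
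\begin{equation}
\label{eq:second}
\int_{[0,1)^{k}}F^{2}\ll\|w\|_{1}.
\end{equation}

Lemma \ref{lem:overlap} gives $\int F^{2}\ll\sum_{I\subseteq[k]}T_{I}$, where
$$T_{I}:=\iint w(\bs{\omega})w(\bs{\omega}')\prod_{i\in I}D(\omega_{i},\omega_{i}')\prod_{i\notin I}L(\omega_{i},\omega_{i}')\,d\mu^{k}(\bs{\omega})\,d\mu^{k}(\bs{\omega}').$$
We claim that
\begin{equation}
\label{eq:TI}
T_{I}\ll\iint\sqrt{w_{I}(y)w_{I}(y')}\prod_{i\in I}D(y_{i},y_{i}')\,d\mu^{I}(y)\,d\mu^{I}(y'),
\end{equation}
where for $I=\emptyset$ the right-hand side means $\|w\|_{1}$. For $I=[k]$ this holds because $w\leq1$. For $I\neq[k]$ we use $L\geq1$ to obtain
$$\prod_{i\notin I}L(\omega_{i},\omega_{i}')\leq\sum_{j\notin I}L(\omega_{j},\omega_{j}')^{k}.$$
In the term with index $j$, fix $y=\bs{\omega}_{I}$ and $y'=\bs{\omega}'_{I}$, and integrate over the coordinates outside $I\cup\{j\}$. What remains is the integral in Lemma \ref{lem:bilinear}, with
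$$u=w_{I\cup\{j\}}(y,\cdot\,)\qquad\text{and}\qquad u'=w_{I\cup\{j\}}(y',\cdot\,).$$
Since $w$ is spread, these functions are bounded by $1$, and their integrals $w_{I}(y)$ and $w_{I}(y')$ are at most $1$. So Lemma \ref{lem:bilinear} applies and yields (\ref{eq:TI}).

Finally, we bound the square root in (\ref{eq:TI}) by $\frac{1}{2}(w_{I}(y)+w_{I}(y'))$. By (\ref{eq:schur}) and the symmetry of $D$, we find $T_{I}\ll2^{\#I}\|w\|_{1}$. This proves (\ref{eq:second}), and with it Proposition \ref{prop:moment}.

\section{Proof of Corollaries \ref{cor:gallagher} and \ref{cor:DS} and of Proposition \ref{prop:plane}}

\begin{proof}[Proof of Corollary \ref{cor:gallagher}]
The sets (\ref{eq:V}) are solid. They are contained in $[0,1/(2\max_{i}r_{i}))^{k}$, so they form a shrinking family. Let $\bs{\alpha}$ have irrational coordinates.

Suppose that $\langle q\bs{\alpha}\rangle\in U_{q}$. Let $r_{i}$ be the reduced denominator of the fraction in $q^{-1}\mb{Z}$ nearest to $\alpha_{i}$. Then $r_{i}\mid q$ and $\delta_{r_{i}}(\alpha_{i})\leq\|q\alpha_{i}\|/q$, so $\bs{\alpha}\in E_{\bs{r}}$. Since $0<\delta_{r_{1}}(\alpha_{1})\leq1/(2q)$, each $\bs{r}$ arises from only finitely many $q$.

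Conversely, suppose that $\bs{\alpha}\in E_{\bs{r}}$. Then there is a common multiple $q$ of $r_{1},\dotsc,r_{k}$ with $(q\delta_{r_{i}}(\alpha_{i}))_{i}\in U_{q}$. As $\|q\alpha_{i}\|\leq q\delta_{r_{i}}(\alpha_{i})$, we get $\langle q\bs{\alpha}\rangle\in U_{q}$. Each $q$ arises from only finitely many $\bs{r}$.

Thus there is a solution $q$ if and only if $\bs{\alpha}$ lies in some $E_{\bs{r}}$, and there are infinitely many if and only if $\bs{\alpha}$ lies in infinitely many $E_{\bs{r}}$. Both assertions now follow from Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:plane}]
Let $H=H(\mc{V})$. The section of $H$ above the point $(r,x)$ of the first factor has Catlin sum $d_{1}(r,x)$, and this is non-increasing in $x$. Hence $M_{\{1\}}(H)=\{(r,x):x<\theta_{1}(r)\}$ up to a null set, and similarly for $M_{\{2\}}(H)$. The three series are therefore the three terms of $S(H)$, and we apply Corollary \ref{cor:gallagher}.
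\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:DS}]
Put $V_{(q,\dotsc,q)}:=q^{-1}U_{q}$, and let all other $V_{\bs{r}}$ be empty. This family is shrinking, and the set in the corollary consists of the points that lie in infinitely many $E_{\bs{r}}$. Let $\Omega_{q}:=\{q\}\times(0,1/(2q))$, so that $\mu(\Omega_{q})\leq1/2$. By induction on $\#K$, every Borel set $H'\subseteq\Omega_{q}^{K}$ satisfies $S(H')=\mu^{K}(H')\leq1$, since its only heavy points are its own elements. Every proper section of $H(\mc{V})$ is of this form. So the only heavy points for $H(\mc{V})$ are its elements, and
$$S(H(\mc{V}))=\mu^{k}(H(\mc{V}))=\sum_{q}\left(\frac{\varphi(q)}{q}\right)^{k}\lambda(U_{q}).$$
The claim follows from Theorem \ref{thm:main}.
\end{proof}

\section{Proof of Corollary \ref{cor:volume}}

Let $k\geq2$, let $\mc{V}$ be given by (\ref{eq:V}), and let $H:=H(\mc{V})$. For $q\in\mb{N}$, consider the set
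$$B_{q}:=\left\{((r_{i},x_{i}))_{i}\in\Omega^{k}:r_{1},\dotsc,r_{k}\mid q,\ q\bs{x}\in U_{q}\right\}\subseteq H.$$
Let $B_{q}^{*}$ be the part of $B_{q}$ where $\lcm(r_{1},\dotsc,r_{k})=q$. The sets $B_{q}^{*}$ are pairwise disjoint. By the identity $\sum_{r\mid q}\varphi(r)=q$ and M\"obius inversion,
\begin{equation}
\label{eq:jordan}
\mu^{k}(B_{q}^{*})=\lambda(U_{q})\prod_{p\mid q}(1-p^{-k})\geq\frac{\lambda(U_{q})}{\zeta(2)}.
\end{equation}

The convergence case of the corollary follows from the Borel--Cantelli lemma. For the divergence case, by Corollary \ref{cor:gallagher}, it suffices to assume that $S:=S(H)<\infty$ and to deduce that $\sum_{q}\lambda(U_{q})<\infty$. We may suppose that $\eta\leq1$, and we put $\varepsilon:=\eta/2$. In this argument, implied constants may depend on $C$, $\eta$ and $S$. We use the bound of Dyer and Harman \cite{DH}: every finite set $\mc{Q}\subset\mb{N}$ satisfies
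\begin{equation}
\label{eq:DH}
\sum_{q,q'\in\mc{Q}}\frac{\gcd(q,q')}{\sqrt{qq'}}\ll_{\varepsilon}(\#\mc{Q})^{1+\varepsilon}.
\end{equation}

For $j\geq1$, let
$$\mc{Q}_{j}:=\left\{q:2^{-j}\leq\lambda(U_{q})<2^{1-j}\right\},\qquad s_{j}:=\sum_{q\in\mc{Q}_{j}}\mu^{k}\left(B_{q}^{*}\cap M_{[k]}(H)\right).$$
Then $\sum_{j}s_{j}\leq S$. Fix a finite set $\mc{Q}\subseteq\mc{Q}_{j}$, and put $v:=2^{-j}\#\mc{Q}$. Every point of $H$ has a projection in one of the sets $M_{I}(H)$. So (\ref{eq:jordan}) gives
\begin{equation}
\label{eq:v}
v\ll s_{j}+\sum_{\emptyset\neq I\subsetneq[k]}\int_{M_{I}(H)}\sum_{q\in\mc{Q}}f_{q,I}\,d\mu^{I},\qquad f_{q,I}(y):=\mu^{[k]\setminus I}\left((B_{q})_{y}\right).
\end{equation}

Fix $I$. For $\bs{t}\in[0,\infty)^{I}$, let $h_{q}(\bs{t})$ be the volume of the section of $U_{q}$ above $\bs{t}$. By hypothesis $h_{q}\ll2^{-j\eta}$, and $\int h_{q}=\lambda(U_{q})$, so $\int h_{q}^{2}\ll2^{-j(1+\eta)}$. At a point $y=((r_{i},x_{i}))_{i\in I}$, the function $f_{q,I}$ equals $h_{q}(q\bs{x})$ if all the $r_{i}$ divide $q$, and it vanishes otherwise. By the Cauchy--Schwarz inequality, for $q,q'\in\mc{Q}$ we get
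$$\int f_{q,I}f_{q',I}\,d\mu^{I}=\gcd(q,q')^{\#I}\int h_{q}(q\bs{x})h_{q'}(q'\bs{x})\,d\bs{x}\ll\left(\frac{\gcd(q,q')}{\sqrt{qq'}}\right)^{\#I}2^{-j(1+\eta)}.$$
Together with (\ref{eq:DH}), this shows that
$$\int\Big(\sum_{q\in\mc{Q}}f_{q,I}\Big)^{2}d\mu^{I}\ll(2^{j}v)^{1+\varepsilon}\,2^{-j(1+\eta)}=v^{1+\varepsilon}2^{-j\varepsilon}.$$
Since $\mu^{I}(M_{I}(H))\leq S$, another application of the Cauchy--Schwarz inequality turns (\ref{eq:v}) into
$$v\ll s_{j}+v^{(1+\varepsilon)/2}\,2^{-j\varepsilon/2}.$$
Hence $v\ll s_{j}+2^{-j\varepsilon}$, uniformly in $\mc{Q}$. It follows that $\sum_{q\in\mc{Q}_{j}}\lambda(U_{q})\ll s_{j}+2^{-j\varepsilon}$. Summing over $j$ completes the proof.

The following adaptation of the example in \cite{DS} shows that some hypothesis on the shapes is needed.

\begin{example}
\label{ex:boxes}
Let $k\geq2$. Choose disjoint finite sets of primes $\mc{R}_{1},\mc{R}_{2},\dotsc$ with $\sum_{p\in\mc{R}_{j}}1/p\geq2^{jk}$, and let $N_{j}$ be the product of the primes in $\mc{R}_{j}$. For $q=N_{j}/p$ with $p\in\mc{R}_{j}$, put
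$$U_{q}:=[0,2^{-j}/p)\times[0,2^{-j})^{k-1},$$
and let all other $U_{q}$ be empty. Then $\diam U_{q}\to0$ and $\sum_{q}\lambda(U_{q})=\infty$. By (\ref{eq:jordan}), the series $\sum_{\bs{r}}\varphi(r_{1})\dotsm\varphi(r_{k})\lambda(V_{\bs{r}})=\mu^{k}(H)$ diverges as well. However, $\langle q\bs{\alpha}\rangle\in U_{q}$ implies $\|N_{j}\alpha_{1}\|<2^{-j}$. For almost every $\alpha_{1}$ this happens for only finitely many $j$, so $W(\mc{U})$ is null.
\end{example}

\section{Proof of Corollary \ref{cor:forms}}

For $\bs{u}\in\mc{P}$, let $A_{\bs{u}}$ be the set of matrices $\bs{X}$ for which some non-zero integer multiple $\bs{q}$ of $\bs{u}$ satisfies $\langle\bs{q}\bs{X}\rangle\in U_{\bs{q}}$. This condition depends only on $\bs{u}\bs{X}$ modulo $\mb{Z}^{k}$, which is uniformly distributed. So Corollary \ref{cor:gallagher} gives
$$\lambda(A_{\bs{u}})\asymp\min\{1,S(\mc{U}^{\bs{u}})\},$$
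uniformly in $\bs{u}$. It also shows that, for almost every $\bs{X}$, the number of solutions that are multiples of $\bs{u}$ is finite if $S(\mc{U}^{\bs{u}})<\infty$, and infinite otherwise.

Suppose that $\sum_{\bs{u}}S(\mc{U}^{\bs{u}})<\infty$. Then almost every $\bs{X}$ lies in only finitely many $A_{\bs{u}}$, and each of these directions contains only finitely many solutions. This proves the convergence case.

Suppose that the sum is infinite. If one of its terms is infinite, we are done by the remark above. Otherwise $\sum_{\bs{u}}\lambda(A_{\bs{u}})=\infty$. Distinct vectors $\bs{u},\bs{u}'\in\mc{P}$ are linearly independent. Hence $\bs{X}\mapsto(\bs{u}\bs{X},\bs{u}'\bs{X})$ is a surjective homomorphism of tori, and it preserves Haar measure. The sets $A_{\bs{u}}$ are therefore pairwise independent. By the Borel--Cantelli lemma for pairwise independent events, almost every $\bs{X}$ lies in infinitely many of them.

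\end{document}
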